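\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathcal C}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}
\title[Removable singularities]{Removable singularities for equations with arbitrary convex absorption}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the compact sets that are removable for $-\Delta u+g(u)=0$, where $g$ is odd and convex on $[0,\infty)$, with no assumption on the growth of $g$. The criterion is the vanishing of a capacity defined by a scalar recursion over dyadic scales. Its null sets are those of the usual Orlicz capacity if the conjugate of $g$ satisfies the $\Delta_2$ condition, but not in general: a point may be non-removable although it carries no good measure. If $g$ and its conjugate both satisfy $\Delta_2$, we also prove that the maximal solution outside any compact set is the supremum of solutions with measure data. This settles a uniqueness question left open by Marcus.
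\end{abstract}
\maketitle

\section{Introduction}

This paper is concerned with the singularities of solutions of
\begin{equation}\label{eq}
-\Delta u+g(u)=0 .
\end{equation}
Here and below $g\in C(\R)$ is odd, convex on $[0,\infty)$ and positive on $(0,\infty)$, and $\Omega$ is a bounded $C^2$ domain in $\R^N$, $N\ge3$. A compact set $F\subset\Omega$ is \emph{removable} if every solution $u\in C^2(\Omega\setminus F)$ of \eqref{eq} is the restriction of a solution in $\Omega$. We ask which sets are removable.

The usual way to produce a singular solution is to solve
\begin{equation}\label{bvp}
-\Delta u+g(u)=\nu\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega,
\end{equation}
for a finite positive measure $\nu$. This means that $g(u)\in L^1(\Omega)$ and $u+G[g(u)]=G[\nu]$, where $G$ is the Green operator of $\Omega$. There is at most one solution. If it exists we denote it by $v_\nu$ and call $\nu$ \emph{good}. Put
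\[
V_F=\sup\{v_\nu:\ \nu\ge0\text{ good},\ \supp\nu\subset F\}.
\]
Under the Keller--Osserman condition \cite{Ke,Os},
\begin{equation}\label{KO}
\int_1^\infty\frac{dt}{\sqrt{t\,g(t)}}<\infty ,
\end{equation}
there is also a largest solution $U_F$ of \eqref{eq} in $\Omega\setminus F$ vanishing on $\partial\Omega$. Clearly $V_F\le U_F$.

For $g(t)=|t|^{q-1}t$ the theory is complete. Brezis and V\'eron \cite{BV} showed that points are removable when $q\ge N/(N-2)$. Baras and Pierre \cite{BP} proved that $F$ is removable exactly when its Bessel capacity $C_{2,q'}$ vanishes, that is, when $V_F=0$. Marcus and V\'eron \cite{MV09} proved that $U_F=V_F$.

For other nonlinearities, isolated singularities were studied by V\'azquez and V\'eron \cite{VV}. Work on general sets has relied on Orlicz capacities. Kuznetsov \cite{Ku} characterized removable singularities in this way under power-like restrictions on $g$. V\'eron \cite{Ve} treated $g(t)=e^t-1$; for interior sets he obtained a criterion valid for increasing limits of moderate solutions. He also observed that his method for general convex $g$ needs a condition such as $\Delta_2$ on the conjugate function $g^*$. Ancona and Marcus \cite{AM} characterized the boundary sets that are removable for moderate solutions, assuming a scale invariant a priori bound. Marcus \cite{Ma} characterized the good measures when $g$ and $g^*$ both satisfy $\Delta_2$. In the same class he defined generalized solutions of \eqref{bvp} for measures that are infinite on $F$, and proved that they are unique provided $U_F=V_F$. This identity was left open, except for powers and for subcritical $g$.

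We give a necessary and sufficient condition for removability that holds for every $g$ as above. To our knowledge no such condition was known. We also show that a new capacity is really needed, because the Baras--Pierre principle, that $U_F=0$ if and only if $V_F=0$, is false for general convex $g$. The principle is true when $g^*$ satisfies $\Delta_2$. In the class considered in \cite{Ma} we prove that $U_F=V_F$ for every compact $F$.

The proof of the criterion uses neither duality nor singular integral estimates. We construct sub- and supersolutions directly, one scale at a time.

\section{Statement of results}

Put $a(t)=g(t)/t$ for $t>0$ and $a(0)=g'(0+)$. This function is continuous and nondecreasing. For $t\ge0$ let $r\mapsto\Lambda_r(t)$ be the solution of
\[
\lambda''=a(t\lambda)\lambda,\qquad\lambda(0)=1,\quad\lambda'(0)=0,
\]
with the value $\infty$ from the blow-up time on. Thus $\xi(r)=t\Lambda_r(t)$ solves $\xi''=g(\xi)$, $\xi(0)=t$, $\xi'(0)=0$, and $\Lambda$ is obtained from $g$ by a quadrature.

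We write $r_k=2^{-k}$. Balls are open, measures are positive, finite and compactly supported, and $|\nu|$ is the total mass of $\nu$.

\begin{definition}
Given an integer $j\ge0$, a measure $\nu$ and a point $z$, let $u_{j-1}=0$, $y_j=1$ and, for $k\ge j$,
\begin{equation}\label{rec}
u_k=u_{k-1}+y_k\,r_k^{2-N}\nu(B(z,r_k)),\qquad y_{k+1}=y_k\,\Lambda_{r_k}(u_k).
\end{equation}
If some $y_k$ is infinite, all later ones are taken to be infinite. We say that $\nu$ is \emph{$j$-admissible} if all the $y_k$ are finite at every $z\in\supp\nu$. For a compact set $F$ put
\[
\CC_j(F)=\sup\{|\nu|:\ \nu\text{ is $j$-admissible},\ \supp\nu\subset F\}.
\]
\end{definition}

Here $u_k$ models the size of a solution at distance $r_k$ from $z$. The number $y_k$ is the factor by which the flux at that scale must exceed the outgoing flux in order to make up for the absorption. Our main result is the following.

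\begin{theorem}\label{T1}
A compact set $F\subset\Omega$ is removable for \eqref{eq} if and only if $\CC_0(F)=0$.
\end{theorem}

The criterion involves only the masses of balls. This gives an invariance that is not apparent from the equation.

\begin{corollary}\label{C1}
The class of removable sets is preserved by bi-Lipschitz maps $F\to\R^N$. Two nonlinearities $g,\tilde g$ as above have the same removable sets if, for some $M\ge1$,
\[
M^{-1}g(t/M)\le\tilde g(t)\le Mg(Mt)\quad\text{for all }t>0.
\]
\end{corollary}

Next we compare $\CC_0$ with the Orlicz capacity used in \cite{Ma},
\[
C_{2,g^*}(F)=\sup\Big\{|\nu|:\ \supp\nu\subset F,\ \int_\Omega g(G[\nu])\,dx\le1\Big\}.
\]
Consider the condition
\begin{equation}\label{nabla}
g(bt)\ge2b\,g(t)\quad\text{for all }t>t_0,
\end{equation}
for some $b>1$ and $t_0\ge0$. It is the $\Delta_2$ condition for $g^*$ near infinity \cite{KR}. It implies \eqref{KO} and puts no upper bound on $g$. For instance it holds for $e^t-1$.

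\begin{theorem}\label{T2}
Assume \eqref{nabla}. For a compact set $F\subset\Omega$ the following are equivalent: {\rm(a)} $F$ is removable; {\rm(b)} $V_F=0$; {\rm(c)} $C_{2,g^*}(F)=0$.
\end{theorem}

\begin{theorem}\label{T3}
Assume that \eqref{nabla} holds with $t_0=0$ and that $g(2t)\le Cg(t)$ for all $t>0$. Then $U_F=V_F$ in $\Omega\setminus F$ for every compact set $F\subset\Omega$.
\end{theorem}

These hypotheses hold throughout the class $\mathcal G_2$ of \cite{Ma}. Hence the assumption $U_F=V_F$ in the uniqueness statement \cite[Theorem 2.3(i)]{Ma} is always satisfied. We do not decide here whether the doubling condition on $g$ is needed in Theorem~\ref{T3}. Condition \eqref{nabla}, however, cannot be replaced by \eqref{KO} in either of the last two theorems.

\begin{theorem}\label{T4}
There is a nonlinearity $g\in C^1(\R)$, satisfying \eqref{KO} and $g(2t)\le32g(t)$ for $t>0$, such that for every $z\in\Omega$
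\[
C_{2,g^*}(\{z\})=0,\qquad V_{\{z\}}=0,\qquad U_{\{z\}}\ne0 .
\]
\end{theorem}

For this $g$, both $0$ and $U_{\{z\}}$ are generalized solutions, in the sense of \cite{Ma}, for the measure that is infinite at $z$ and zero elsewhere.

\section{Proof of Theorem \ref{T1}}

We begin with some standard facts; see \cite{MVbook}. In this section a subsolution (supersolution) is a continuous function with $\Delta w\ge g(w)$ (respectively $\Delta w\le g(w)$) in the sense of distributions. These obey the comparison principle. By convexity,
\begin{equation}\label{super}
g(s)+g(t)\le g(s+t)\qquad(s,t\ge0).
\end{equation}
Assume \eqref{KO} and let $O_n$ be smooth neighborhoods shrinking to $F$. The minimal solutions in $\Omega\setminus\overline O_n$ that vanish on $\partial\Omega$ and blow up on $\partial O_n$ decrease to $U_F$. Hence $U_F$ dominates every subsolution in $\Omega\setminus F$ that vanishes on $\partial\Omega$, and \eqref{super} gives
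\begin{equation}\label{subadd}
U_{E\cup F}\le U_E+U_F .
\end{equation}
We denote by $\Gamma$ the Newton kernel, $-\Delta\Gamma=\delta_0$.

\begin{lemma}\label{Lode}
{\rm(a)} $\Lambda_r(t)$ is nondecreasing in $r$ and $t$, and continuous in $t$ as a map into $[1,\infty]$. Moreover $\Lambda_{Mr}(t)-1\ge M(\Lambda_r(t)-1)$ for $M\ge1$.

{\rm(b)} $\Lambda_r(t)\ge1+\frac12r^2a(t)$. If $\ell$ is finite and $1\le\ell\le\Lambda_r(t)$, then $\ell-1\le\frac12r^2a(\ell t)\ell$. In particular, $\Lambda_r(t)>2$ implies $r^2a(2t)\ge1$.

{\rm(c)} If $t>0$ and $\Lambda_r(t)<\infty$, then $r\le2\sum_{n\ge0}a(2^nt)^{-1/2}$. If \eqref{KO} holds, then $T(r):=\sup\{t:\Lambda_r(t)<\infty\}$ is finite for all $r>0$. If \eqref{KO} fails, $\Lambda$ is finite everywhere.
\end{lemma}

\begin{proof}
Parts (a) and (b) follow from comparison and continuous dependence for the differential equation, and from the fact that $\lambda''$ is nonnegative and nondecreasing.

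For (c), note that $(\xi')^2=2\int_t^\xi g\ge a(\tau)(\xi^2-\tau^2)$ when $\xi\ge\tau\ge t$. So $\xi$ passes from $\tau$ to $2\tau$ in time at most $2a(\tau)^{-1/2}$, which gives the bound on $r$. Under \eqref{KO} the series tends to $0$ as $t\to\infty$. If \eqref{KO} fails, the inequality $(\xi')^2\le2\xi g(\xi)$ prevents blow-up.
\end{proof}

\begin{lemma}\label{Lshift}
$\CC_0(F)\le\CC_j(F)$ for every $j$. If $\CC_j(F)>0$ for some $j$, then $\CC_0(F)>0$.
\end{lemma}

\begin{proof}
The sequences \eqref{rec} increase when $\nu$ is increased or $j$ is lowered. This proves the first assertion. It also shows that any measure smaller than a $j$-admissible one is $j$-admissible.

Let $j\ge1$ and $\CC_j(F)>0$. Then $F$ carries a $j$-admissible $\nu\ne0$ with $\diam\supp\nu<r_j$, and with $t=r_j^{2-N}|\nu|$ so small that $Y=\prod_{k=0}^{j-1}\Lambda_{r_k}(t)<\infty$. Fix $z\in\supp\nu$, so that $u_j=t$. Let $\tilde u_k,\tilde y_k$ be the sequences for $\nu/(2jY)$, started at index $0$. By induction, for $k<j$,
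\[
\tilde u_k\le t/2,\qquad\tilde y_{k+1}\le\prod_{i=0}^k\Lambda_{r_i}(t)\le Y .
\]
A second induction gives $\tilde y_k\le Yy_k$ and $\tilde u_k\le t/2+u_k/2\le u_k$ for $k\ge j$. Thus $\nu/(2jY)$ is $0$-admissible.
\end{proof}

The next lemma replaces the equilibrium measure of potential theory. We use the Knaster--Kuratowski--Mazurkiewicz theorem \cite{KKM}: if closed subsets $A_z$ of a simplex are indexed by its vertices, and each face is covered by the sets indexed by the vertices of that face, then the $A_z$ have a common point.

\begin{lemma}\label{Lkkm}
Assume \eqref{KO}. Let $F\ne\emptyset$ be compact and $M>\CC_j(F)$. There exist $n\ge j$, a finite set $Z\subset F$ and a measure $\nu$ on $Z$ with $|\nu|=M$, such that the balls $B(z,r_n)$, $z\in Z$, cover $F$ and $y_{n+1}=\infty$ at every point of $Z$.
\end{lemma}

\begin{proof}
We claim that there is $n$ such that every measure of mass $M$ on $F$ has a point in its support at which $y_{n+1}=\infty$. If not, there are measures $\nu^n$ of mass $M$ on $F$ such that $u_k\le T(r_k)$ on $\supp\nu^n$ for $j\le k\le n$. Along a subsequence they converge weakly to a measure $\nu$ of mass $M$. Given $z\in\supp\nu$, choose $z_n\in\supp\nu^n$ with $z_n\to z$. Then
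\[
\liminf_{n\to\infty}\nu^n(B(z_n,r_k))\ge\nu(B(z,r_k))>0 .
\]
By Lemma~\ref{Lode}(a) and induction on $k$, the values of $u_k$ and $y_k$ for $(\nu,z)$ do not exceed the lower limits of those for $(\nu^n,z_n)$. Hence $y_kr_k^{2-N}\nu(B(z,r_k))\le T(r_k)$ for all $k$. So $\nu$ is $j$-admissible, which contradicts $M>\CC_j(F)$.

Choose a finite $Z\subset F$ such that the balls $B(z,r_n)$ cover $F$. In the simplex of measures of mass $M$ on $Z$, let $A_z$ be the set where $y_{n+1}=\infty$ at $z$. It is closed by Lemma~\ref{Lode}(a). The claim says that each face is covered as required, so the $A_z$ have a common point.
\end{proof}

\begin{proposition}\label{Pup}
Assume \eqref{KO}. There are constants $K$ and $C$, depending only on $N$, such that for every compact $F\subset\Omega$ and every $j\ge0$,
\[
U_F(x)\le C\,\CC_j(F)\dist(x,F)^{2-N}\qquad\text{if }\dist(x,F)\ge2Kr_j .
\]
\end{proposition}

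\begin{proof}
Let $M>\CC_j(F)$ and take $n,Z,\nu$ from Lemma~\ref{Lkkm}. Put $R_k=Kr_k$, with $K\ge4$ to be chosen. In Steps 1 and 2 the letter $C$ denotes constants that depend on $N$ but not on $K$. Fix a large number $L>2$. Starting with $\nu_j=\nu$, define for $j\le k\le n$
\begin{gather*}
c_k(x)=r_k^{2-N}\nu_k\big(B(x,\tfrac32R_k)\big),\qquad t_k=c_j+\dots+c_k,\\
\ell_k=\min\{L,\Lambda_{r_k}(t_k)\},\qquad
d\nu_{k+1}(z)=\Big(\inf_{B(z,R_k)}\ell_k\Big)\,d\nu_k(z).
\end{gather*}

\emph{Step 1: a potential.} Let $\sigma_k$ be the uniform probability density on $B(0,R_k)$. Put $\psi_j=\Gamma*\sigma_j$ and $\psi_k=\Gamma*(\sigma_k-\sigma_{k-1})$ for $k>j$. For $k>j$ the function $\psi_k$ is radial, strictly decreasing in $B(0,2R_k)$ and zero outside this ball. By scaling, there is $\gamma=\gamma(N)>0$ such that $\psi_k\ge\gamma R_k^{2-N}$ on $B(0,\frac74R_k)$ for all $k\ge j$. Let
\[
w_0=2\gamma^{-1}K^{N-2}\sum_{k=j}^n\psi_k*\nu_k .
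\]
Then
\begin{equation}\label{w0low}
w_0(x')\ge2t_k(x)\qquad\text{if }|x-x'|\le R_k/4 .
\end{equation}
Summation by parts gives
\[
-\Delta\sum_{k=j}^n\psi_k*\nu_k=\sigma_n*\nu_n-\sum_{k=j}^{n-1}\sigma_k*(\nu_{k+1}-\nu_k).
\]
On $B(x,R_k)$ we have $\nu_{k+1}\le\ell_k(x)\nu_k$. Therefore, by Lemma~\ref{Lode}(b),
\[
\Delta w_0\le CK^{-2}\sum_kr_k^{-2}(\ell_k-1)c_k\le CK^{-2}\sum_ka(\ell_kt_k)\ell_kc_k .
\]
The terms with $\ell_k\le2$ add up to at most $2a(2t_n)t_n=g(2t_n)\le g(w_0)$. Since $c_k\le t_k$, we obtain
\begin{equation}\label{w0lap}
\Delta w_0\le CK^{-2}\Big(g(w_0)+\sum_{k:\,\ell_k>2}g(\ell_kt_k)\Big).
\end{equation}

\emph{Step 2: bumps.} For $j\le k\le n$ put $\rho_k=R_k/16$. Cover $\R^N$ by balls $B(p,\rho_k)$ such that the balls $B(p,3\rho_k)$ have overlap at most $C$. Let $\tau=\sup_{B(p,\rho_k)}t_k$. Call the pair $(k,p)$ \emph{active} if $\tau>0$ and $\Lambda_{r_k}(\tau)>2$. There are finitely many active pairs.

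Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,2]$ and $\chi=0$ on $[3,\infty)$. For an active pair, writing $s=|x-p|/\rho_k$, put
\[
\beta_{k,p}(x)=\begin{cases}
\tau\min\{L,\Lambda_{r_k}(\tau)\},&s\le1,\\
\tau\min\{L,\Lambda_{(2-s)r_k}(\tau)\},&1\le s\le2,\\
\tau\chi(s),&s\ge2.
\end{cases}
\]
This function is radially nonincreasing, and its profile is $C^1$ except for one concave corner. Hence
\begin{equation}\label{bump}
\Delta\beta_{k,p}\le CK^{-2}\big(g(\beta_{k,p})+\tau r_k^{-2}\,1_{B(p,3\rho_k)}\big).
\end{equation}
Let $w=w_0+\sum\beta_{k,p}$, the sum being over the active pairs.

Fix $x$ and consider the active pairs with $x\in B(p,3\rho_k)$. For each of them $2\tau\le w_0(x)$ by \eqref{w0low}, and then $r_k^{-2}\le a(2\tau)\le a(w_0(x))$ by Lemma~\ref{Lode}(b). Summing a geometric series up to the largest such $k$, we find that over these pairs
\[
\sum\tau r_k^{-2}\le Cw_0(x)\,a(w_0(x))=Cg(w_0(x)).
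\]
Next, if $\ell_k(x)>2$ and $t_k(x)>0$, then any ball $B(p,\rho_k)$ containing $x$ is active, and
\begin{equation}\label{bumplow}
\beta_{k,p}(x)\ge\ell_k(x)t_k(x).
\end{equation}
Combining these two facts with \eqref{w0lap}, \eqref{bump} and \eqref{super}, we get $\Delta w\le CK^{-2}g(w)$. We now fix $K=K(N)$ so that $w$ is a supersolution in $\R^N$.

\emph{Step 3: $w$ is large near $F$.} For $z\in Z$ let $u_k,y_k$ be given by \eqref{rec}, and let $m=m(z)\le n$ be the first index with $\Lambda_{r_m}(u_m)=\infty$. Note that $u_m>0$. Take $L$ larger than the finitely many numbers $\Lambda_{r_k}(u_k)$ with $z\in Z$ and $k<m(z)$. We claim that, for $j\le k\le m$,
\[
\nu_k\ge y_k\nu\ \text{ on }B(z,r_k),\qquad t_k\ge u_k\ \text{ on }B(z,\tfrac54R_k).
\]
The first inequality is trivial for $k=j$. If it holds up to index $k$, then so does the second, because $B(x,\frac32R_i)\supset B(z,r_i)$ for $x\in B(z,\frac54R_k)$ and $i\le k$. If $k<m$, the second inequality gives the first at index $k+1$, because $B(z',R_k)\subset B(z,\frac54R_k)$ for $z'\in B(z,r_{k+1})$. This proves the claim.

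It follows that $\ell_m=L$ on $B(z,r_n)$, and $w\ge Lu_m$ there by \eqref{bumplow}. Thus $w\ge cL$ on the neighborhood $O=\bigcup_{z\in Z}B(z,r_n)$ of $F$, where $c>0$ and $O$ do not depend on $L$.

Since $U_F$ is bounded on $\Omega\cap\partial O$, comparison gives $U_F\le w$ in $\Omega\setminus O$ when $L$ is large. If $\dist(x,F)\ge2R_j$, all the bumps and all the terms $\psi_k*\nu_k$ with $k>j$ vanish at $x$. At such points
\[
w(x)=2\gamma^{-1}K^{N-2}\,\Gamma*\nu(x)\le C(N)\,M\dist(x,F)^{2-N}.
\]
Let $M\downarrow\CC_j(F)$.
\end{proof}

We turn to subsolutions. Let $\omega_\rho$ be the uniform probability measure on the sphere $|x|=\rho$.

\begin{lemma}\label{Lblock}
There are constants $\kappa,c>0$, depending only on $N$, with the following property. If $r,\rho,t>0$ and $\Lambda_r(t)<\infty$, there is a Lipschitz function $\phi$ on $\R^N$, depending continuously on $t$, such that $0\le\phi\le\Lambda_r(t)$, $\phi>0$ for $\rho/2\le|x|<\rho$, $\phi=0$ for $|x|\ge\rho$, and
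\[
\Delta\phi\ge\kappa\rho^{N-2}\big(\omega_\rho-\Lambda_r(t)\,\omega_{\rho/2}\big)+c\,(r/\rho)^2\,a\big(t\max\{1,\phi\}\big)\,\phi .
\]
\end{lemma}

\begin{proof}
Let $h$ be harmonic in the annulus $\rho/2<|x|<\rho$, equal to $1$ on the inner sphere and to $0$ on the outer one. Its flux is $\kappa\rho^{N-2}$, and $|\nabla h|\ge c/\rho$. Let $\theta=r/\Theta$, with $\Theta=\Theta(N)\ge2$ to be chosen, and put
\[
f(s)=s+\Lambda_{\theta s}(t)-1\quad(0\le s\le1),\qquad\alpha=(\theta/\rho)^2a(tf(1)).
\]
Define $\phi=f(h)$ in the annulus, $\phi=0$ for $|x|\ge\rho$, and
\[
\phi(x)=f(1)\big(1-\alpha(\rho^2/4-|x|^2)\big)^+\qquad\text{for }|x|\le\rho/2 .
\]
Since $\max\{1,f(s)\}\le\Lambda_{\theta s}(t)$, we have $\phi\le\Lambda_r(t)$ and $f''\ge\theta^2a(t\max\{1,f\})f$. In the annulus $\Delta\phi=f''(h)|\nabla h|^2$, and in the inner ball $\Delta\phi\ge2N\alpha\phi$. This gives the last term of the inequality.

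It remains to compute the jumps of the radial derivative. Since $f'(0)=1$, the jump on $|x|=\rho$ contributes $\kappa\rho^{N-2}\omega_\rho$. The jump on $|x|=\rho/2$ contributes $-\kappa\rho^{N-2}Q\,\omega_{\rho/2}$, where, with $\xi(s)=t\Lambda_s(t)$,
\[
Q=1+t^{-1}\big(\theta\xi'(\theta)+C_1\theta^2\xi''(\theta)\big),\qquad C_1=C_1(N).
\]
As $\xi''$ is nondecreasing, $\xi(2\theta)-t\ge\theta\xi'(\theta)+\frac12\theta^2\xi''(\theta)$. With $C_2=\max\{1,2C_1\}$, Lemma~\ref{Lode}(a) gives
\[
Q\le1+C_2(\Lambda_{2\theta}(t)-1)\le\Lambda_{2C_2\theta}(t).
\]
Take $\Theta=2C_2$.
\end{proof}

\begin{proposition}\label{Plow}
Let $\nu\ne0$ be $j$-admissible, with support $S$. There is a subsolution $w\ge0$ in $\R^N\setminus S$, not identically zero, that vanishes where $\dist(x,S)\ge r_j$.
\end{proposition}

\begin{proof}
Starting with $\nu_j=\nu$, define for $z\in S$ and $k\ge j$
\[
t_k(z)=\sum_{i=j}^kr_i^{2-N}\nu_i(B(z,r_i/2)),\qquad d\nu_{k+1}(z)=\Lambda_{r_k}(t_k(z))\,d\nu_k(z).
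\]
To see that this makes sense, fix $z_0\in S$ and let $u_k,y_k$ be given by \eqref{rec} at $z_0$. We claim that
\[
\nu_k\le y_k\nu\ \text{ on }B(z_0,r_k),\qquad t_k\le u_k\ \text{ on }S\cap B(z_0,r_k/2).
\]
The first inequality up to index $k$ gives the second, because $B(z,r_i/2)\subset B(z_0,r_i)$ for $z\in B(z_0,r_k/2)$ and $i\le k$. The second then gives the first at index $k+1$, because $r_{k+1}=r_k/2$. So the claim follows by induction. As $S$ is compact, each function $\Lambda_{r_k}(t_k)$ is bounded on $S$. Each $t_k$ is positive and lower semicontinuous.

Put $\rho_k=r_k/K$, with $K\ge6$ to be chosen. Let $\phi_{k,z}$ be the function of Lemma~\ref{Lblock} for $(r,\rho,t)=(r_k,\rho_k,t_k(z))$. Define
\[
W(x)=\sum_{k\ge j}r_k^{2-N}\int\phi_{k,z}(x-z)\,d\nu_k(z),\qquad x\notin S .
\]
The sum is locally finite, so $W$ is continuous, and $W=0$ where $\dist(x,S)\ge\rho_j$. If $z\in S$ has maximal first coordinate, then $W(z+\frac34\rho_je_1)>0$.

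In the lower bound for $\Delta W$ given by Lemma~\ref{Lblock}, the spherical terms telescope. In $\R^N\setminus S$ their sum is
\[
\kappa K^{2-N}\sum_{k\ge j}\big(\omega_{\rho_k}*\nu_k-\omega_{\rho_{k+1}}*\nu_{k+1}\big)=\kappa K^{2-N}\omega_{\rho_j}*\nu\ge0 .
\]
To estimate the remaining terms, fix $x\notin S$. On the set of pairs $(k,z)$ with $z\in S$ and $|x-z|<\rho_k$, consider the measure and the function
\[
d\pi_x=r_k^{2-N}\phi_{k,z}(x-z)\,d\nu_k(z),\qquad\ell(k,z)=t_k(z)\max\{1,\phi_{k,z}(x-z)\}.
\]
The total mass of $\pi_x$ is $W(x)$, and we have shown that $\Delta W\ge cK^2\int a(\ell)\,d\pi_x$. The main point is the estimate
\begin{equation}\label{distr}
\pi_x\{\ell\le\tau\}\le2\tau\qquad(\tau>0).
\end{equation}

To prove it, choose a pair $(k,z_*)$ with $\ell(k,z_*)\le\tau$ and $k$ as large as possible. (If there is none, there is nothing to prove.) For $i<k$ we have $B(x,\rho_i)\subset B(z_*,r_{i+1}/2)$, since $K\ge6$. Also $\phi_{i,z}\le\Lambda_{r_i}(t_i(z))$. So all the pairs with index $i<k$ together have mass at most
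\[
\sum_{i=j}^{k-1}r_i^{2-N}\nu_{i+1}(B(z_*,r_{i+1}/2))\le t_k(z_*)\le\tau .
\]
For a pair $(k,z)$ with $\ell(k,z)\le\tau$ we have $B(z,r_k/2)\supset B(x,\rho_k)$, and therefore
\[
\phi_{k,z}(x-z)\le\frac{\tau}{t_k(z)}\le\frac{\tau}{r_k^{2-N}\nu_k(B(x,\rho_k))}.
\]
So these pairs also have mass at most $\tau$. This proves \eqref{distr}.

Taking $\tau=W(x)/4$ in \eqref{distr}, we obtain
\[
\int a(\ell)\,d\pi_x\ge\tfrac12W(x)\,a(W(x)/4)=2g(W(x)/4).
\]
Hence $w=W/4$ satisfies $\Delta w\ge\frac c2K^2g(w)$, and it is a subsolution if $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
We may assume $F\ne\emptyset$. Suppose first that \eqref{KO} fails. Then every measure is admissible, so $\CC_0(F)>0$. It is known that in this case even a point is not removable (compare \cite{VV,KS}); we recall the argument. Let $z\in\partial F$. In the variable $s=|x-z|^{2-N}$, radial solutions satisfy
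\[
u_{ss}=(N-2)^{-2}s^{-2(N-1)/(N-2)}g(u).
\]
Take $u(s_0)=0$ and $u_s(s_0)=1$, with $s_0>0$ small. As in Lemma~\ref{Lode}(c) there is no blow-up, and $u\ge s-s_0$. This gives a solution in $\Omega\setminus F$ that is unbounded near $z$, so $F$ is not removable.

Now assume \eqref{KO}. Then $F$ is removable if and only if $U_F=0$. Indeed, if $U_F$ extends to a solution in $\Omega$, it vanishes by comparison. Conversely, let $U_F=0$ and let $u$ be a solution in $\Omega\setminus F$. Choose a smooth open set $\Omega'$ with $F\subset\Omega'\Subset\Omega$, and let $\tilde u$ be the solution in $\Omega'$ that equals $u$ on $\partial\Omega'$. Since $g$ is odd and convex on $[0,\infty)$,
\[
|g(s)-g(t)|\ge2g(|s-t|/2)\qquad(s,t\in\R).
\]
By Kato's inequality, $|u-\tilde u|/2$, extended by zero, is a subsolution in $\Omega\setminus F$. Hence $u=\tilde u$ in $\Omega'\setminus F$.

If $\CC_0(F)=0$, then $\CC_j(F)=0$ for all $j$ by Lemma~\ref{Lshift}, and Proposition~\ref{Pup} gives $U_F=0$.

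Finally let $\CC_0(F)>0$. If $F$ contains a closed ball, the solution outside this ball that equals $1$ on its boundary and $0$ on $\partial\Omega$ is positive, so $U_F\ne0$. Otherwise $\Omega\setminus F$ is dense in $\Omega$. Choose $j$ with $r_j<\dist(F,\partial\Omega)$ and a $j$-admissible measure $\nu\ne0$ on $F$. The subsolution $w$ of Proposition~\ref{Plow} is positive somewhere in $\Omega\setminus F$, and $w\le U_F$ there.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C1}]
Suppose that $\tilde g(t)\le Mg(Mt)$ for $t>0$, and that $\Phi:F\to\R^N$ is continuous with $|\Phi z-\Phi z'|\ge M^{-1}|z-z'|$. We may take $M=2^m$ with $m\in\mathbb N$. By comparison, the function $\tilde\Lambda$ associated with $\tilde g$ satisfies $\tilde\Lambda_r(t)\le\Lambda_{Mr}(Mt)$.

Let $\nu\ne0$ be a $0$-admissible measure on $F$ for $g$, and put $\tilde\nu=M^{1-N}\Phi_*\nu$. Let $\tilde u_k,\tilde y_k$ be the sequences for $\tilde g$ and $\tilde\nu$ at $\Phi z$, started at index $m$. By induction $M\tilde u_{k+m}\le u_k$ and $\tilde y_{k+m}\le y_k$. So $\tilde\nu$ is $m$-admissible for $\tilde g$. By Lemma~\ref{Lshift} and Theorem~\ref{T1}, $\Phi(F)$ is not removable for $\tilde g$. Both assertions follow by symmetry.
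\end{proof}

\noindent\emph{Remark.} Theorem~\ref{T1} and its proof are also valid for $N=2$, with two changes. In Proposition~\ref{Pup} one works in $\Omega$ with $\Gamma(x)=(2\pi)^{-1}\log(d/|x|)$, $d=\diam\Omega+4K$, and the factor $\dist(x,F)^{2-N}$ becomes $\log(d/\dist(x,F))$. When \eqref{KO} fails one uses the variable $s=-\log|x-z|$.

\section{Proof of Theorems \ref{T2} and \ref{T3}}

We use the following facts about \eqref{bvp}; see \cite{BMP,MVbook}. A measure $\nu$ with $g(G[\nu])\in L^1(\Omega)$ is good. The solution $v_\nu$ increases with $\nu$, and $0\le v_\nu\le G[\nu]$. If $g(2t)\le Cg(t)$, sums and positive multiples of good measures are good.

Kato's inequality has two further consequences. First, $\min\{v_\nu,1\}$ is a supersolution of $-\Delta w+g(1)w=0$. So $v_\nu$ is locally bounded away from zero in $\Omega$ when $\nu\ne0$. Second, if $\nu$ is good and $h\in L^1(\Omega)$ is nonnegative and compactly supported, with $-\Delta h\le\nu$ and $g(h)\in L^1(\Omega)$, then
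\begin{equation}\label{kato}
v_\nu\ge h-G[g(h)].
\end{equation}

Throughout this section we assume \eqref{nabla}. By iteration, there is $\varepsilon>0$ such that
\begin{equation}\label{nab2}
a(\theta t)\le C\theta^\varepsilon a(t)+C\qquad(0<\theta\le1,\ t\ge0).
\end{equation}
In particular $a(2^nt)\ge c\,2^{\varepsilon n}a(t)$ for large $t$. So \eqref{KO} holds, and by Lemma~\ref{Lode}(c) there is $A=A(g)>0$ such that
\begin{equation}\label{sko}
r^2a(t)\le A\qquad\text{if }r\le1\text{ and }\Lambda_r(t)<\infty .
\end{equation}
The second half of the next proof is a version of Wolff's inequality \cite{HW}.

\begin{lemma}\label{Lenergy}
Let $\nu$ be $j$-admissible and $P(x)=\sum_{k\ge j}r_k^{2-N}\nu(B(x,r_k/2))$. Then
\[
\int_{\R^N}g(P/4)\,dx\le C|\nu|,\qquad\Gamma*\nu\le C\big(P+r_j^{2-N}|\nu|\big),
\]
where $C$ depends only on $g$ and $N$.
\end{lemma}

\begin{proof}
The second inequality follows by splitting $\Gamma$ into dyadic pieces. For the first, fix $z\in\supp\nu$ and put $p_k(z)=\sum_{i=j}^kr_i^{2-N}\nu(B(z,r_i))$. We show that
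\begin{equation}\label{wolff}
\sum_{k\ge j}r_k^2\,a(p_k(z)/2)\le C .
\end{equation}
Let $\alpha_k=r_k^2a(u_k)$ and $s_k=\sum_{i=j}^{k-1}\alpha_i$. By \eqref{sko}, $\alpha_k\le A$. By Lemma~\ref{Lode}(b), $y_k\ge e^{cs_k}$ with $c=c(A)>0$.

Put $n=n(k)=\lfloor s_k/(2A)\rfloor$. Then $k-n\ge j$ and $s_{k-n}\ge nA$, so $y_i\ge e^{cAn}$ for $i\ge k-n$. Splitting the sum $p_k$ at the index $k-n$, we get $p_k\le u_{k-n}+e^{-cAn}u_k$. By \eqref{nab2},
\[
r_k^2a(p_k/2)\le4^{-n}\alpha_{k-n}+Ce^{-\varepsilon cAn}\alpha_k+Cr_k^2 .
\]
For a given $n$, the sums of $\alpha_k$ and of $\alpha_{k-n}$ over $\{k:n(k)=n\}$ are each at most $(2n+3)A$. Summing over $n$ gives \eqref{wolff}.

Let $P_k$ be the partial sums of $P$, with $P_{j-1}=0$. The function $P$ is integrable, hence finite almost everywhere. At a point where it is finite, the increments $P_k-P_{k-1}$ for which $P_k\ge P/2$ add up to at least $P/2$. Thus
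\[
2g(P/4)\le\sum_{k\ge j}a(P_k/2)(P_k-P_{k-1}).
\]
If $|x-z|<r_k/2$, then $P_k(x)\le p_k(z)$. By Fubini's theorem, the integral of the right side is at most $C\int\sum_kr_k^2a(p_k(z)/2)\,d\nu(z)$. Now apply \eqref{wolff}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
If $F$ carries a good measure $\nu\ne0$, then $U_F\ge v_\nu>0$ in $\Omega\setminus F$. So (a) implies (b). Since $g(G[\nu])\in L^1(\Omega)$ makes $\nu$ good, (b) implies (c).

If $F$ is not removable, it carries a $0$-admissible measure $\nu\ne0$ by Theorem~\ref{T1}. By Lemma~\ref{Lenergy} and convexity, $\int_\Omega g(\theta G[\nu])\,dx\le1$ for small $\theta>0$. Hence $C_{2,g^*}(F)>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
The scheme is the one used for powers in \cite{La,MV09}: we bound $U_F$ from above and $V_F$ from below by the same sum over annuli. Write $U=U_F$ and $V=V_F$. By Theorem~\ref{T2} we may assume $V\ne0$. The solutions $v_\nu$ in the definition of $V$ form an upward directed family bounded by $U$, so $V$ is a solution in $\Omega\setminus F$. The hypotheses give exponents $p\ge\varepsilon>0$ such that
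\begin{equation}\label{two}
C^{-1}\theta^pa(t)\le a(\theta t)\le C\theta^\varepsilon a(t)\qquad(0<\theta\le1,\ t>0).
\end{equation}
Below, constants may depend on $g$, $\Omega$ and $F$, but not on $x$.

\emph{Step 1: $U\le CV$.} Fix $i_0\ge1$ with $3r_{i_0}<\dist(F,\partial\Omega)$, and fix $m\in\mathbb N$ with $2^m\ge4K$, where $K$ is as in Proposition~\ref{Pup}. Let $0<\dist(x,F)<r_{i_0}$. For $i\ge i_0$ put
\[
F_i=\{z\in F:\ r_{i+1}\le|z-x|\le r_i\}.
\]
Only finitely many of these sets are nonempty. Choose an $(i+m)$-admissible measure $\nu_i$ on $F_i$ with $|\nu_i|\ge\frac12\CC_{i+m}(F_i)$. Put
\[
e_i=r_i^{2-N}|\nu_i|,\qquad S_k=\sum_{i=i_0}^ke_i,\qquad S=\sum_{i\ge i_0}e_i .
\]
The Keller--Osserman estimate bounds $U_{F\setminus B(x,r_{i_0})}(x)$ by a constant. So \eqref{subadd} and Proposition~\ref{Pup} give
\begin{equation}\label{Uup}
U(x)\le C(1+S).
\end{equation}

If $\nu_i\ne0$, some ball of radius $r_{i+m}$ centered in $\supp\nu_i$ carries a fixed fraction of its mass. Therefore $r_i^2a(e_i)\le C$, by \eqref{sko} and \eqref{two}. Choose $\tau_k$ with $r_k^2a(\tau_k)=1$. For $i\le k$ we have $a(e_i)\le C4^{i-k}a(\tau_k)$, and so $e_i\le C4^{(i-k)/p}\tau_k$ by \eqref{two}. Hence $S_k\le C\tau_k$ and $r_k^2g(S_k)\le CS_k$. Among the indices $k$ with $2^l<S_k\le2^{l+1}$, the terms $r_k^2g(S_k)$ decay geometrically up to a constant factor, so their sum is at most $C2^l$. Summing over $l$,
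\begin{equation}\label{Ssum}
\sum_{k\ge i_0}r_k^2\,g(S_k)\le CS .
\end{equation}

Let $h_i$ be the Green potential of $\nu_i$ in $B(x,2r_i)$, extended by zero. Put $h=\sum h_i$ and $\nu=\sum\nu_i$. Then $-\Delta h\le\nu$ and $h(x)\ge cS$. By Lemma~\ref{Lenergy}, $\nu$ is good and $g(h)\in L^1(\Omega)$.

Let $P^{(i)}$ be the function of Lemma~\ref{Lenergy} for $\nu_i$ and $j=i+m$. Consider the annulus $D_k=\{x':r_{k+1}\le|x'-x|<r_k\}$, $k\ge i_0-1$. On $D_k$ we have $h_i=0$ for $i\ge k+2$, $h_i\le Ce_i$ for $i\le k-2$, and $h_i\le C(P^{(i)}+e_i)$ for the remaining $i$. The doubling condition and Lemma~\ref{Lenergy} give
\[
r_k^{2-N}\int_{D_k}g(h)\,dx'\le Cr_k^2g(S_{k+1})+C\sum_{|i-k|\le1}e_i .
\]
Summing over $k$ and using \eqref{Ssum}, we get $G[g(h)](x)\le CS$. By \eqref{kato} and \eqref{two}, for $0<\theta\le1$,
\[
V(x)\ge v_{\theta\nu}(x)\ge\theta h(x)-G[g(\theta h)](x)\ge\theta\,(c-C\theta^\varepsilon)S .
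\]
Fixing $\theta$ small and recalling \eqref{Uup}, we obtain $U\le C(1+V)$ near $F$. Since $V$ is bounded away from zero there, $U\le CV$ near $F$, with $C\ge1$. As $CV$ is a supersolution, this inequality holds in all of $\Omega\setminus F$.

\emph{Step 2: $V$ tends to $\infty$ at regular points.} Let $\zeta\in\partial F$ be regular for the classical Dirichlet problem in $\Omega\setminus F$. For small $r$, let $h$ be the capacitary potential of $F\cap\overline{B(\zeta,r)}$ in $B(\zeta,2r)$, and let $\mu$ be the capacitary measure. Then $0\le h\le1$ and $h(x)\to1$ as $x\to\zeta$. All multiples of $\mu$ are good, because $G[\mu]$ is bounded. By \eqref{kato},
\[
V\ge v_{k\mu}\ge kh-Cr^2g(k).
\]
Letting $x\to\zeta$, then $r\to0$, then $k\to\infty$, we see that $V(x)\to\infty$ as $x\to\zeta$.

\emph{Step 3: $U=V$.} We use the convexity argument of \cite{MV98}. By Step 1 there is $\delta>0$ such that
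\[
w:=V-\delta(U-V)\ge V/2 .
\]
Since $V$ is a convex combination of $w$ and $U$, the function $w$ is a supersolution in $\Omega\setminus F$.

Let $\nu$ be a good measure on $F$. Then $(v_\nu-w)^+$ is subharmonic in $\Omega\setminus F$ and vanishes on $\partial\Omega$. Put $f=g(v_{4\nu})\in L^1(\Omega)$. We have $V\ge v_{4\nu}=4G[\nu]-G[f]$, so
\[
v_\nu-w\le G[\nu]-\tfrac12V\le\tfrac14(G[f]-V).
\]
For $n\in\mathbb N$ it follows that the subharmonic function
\[
q_n=(v_\nu-w)^+-G[(f-n)^+]
\]
satisfies $q_n\le(Cn-V)^+$. Thus $q_n$ is bounded above. Its upper limit is nonpositive on $\partial\Omega$ and, by Step 2, at every regular point of $\partial F$. The irregular points form a polar set, so $q_n\le0$ by the extended maximum principle \cite{AG}. Letting $n\to\infty$ gives $v_\nu\le w$. Taking the supremum over $\nu$ gives $V\le w$, that is, $U\le V$.
\end{proof}

\section{Proof of Theorem \ref{T4}}

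The nonlinearity will be supercritical at a sparse sequence of levels and affine on a very long interval after each of them. Let $T_0=1$ and
\[
S_{k+1}=2^{N-1}T_k\exp(2^{-k}T_k),\qquad T_{k+1}=S_{k+1}^2/T_k .
\]
Then $4T_k\le S_{k+1}\le T_{k+1}$. Let $g$ be the odd function with $g'(t)=t^2$ on $[0,1]$ and
\[
g'(t)=T_k^2\max\{1,(t/S_{k+1})^4\}\qquad\text{for }T_k\le t\le T_{k+1}.
\]
The function $g'$ is continuous and nondecreasing, and $g'(t)/t^4$ is nonincreasing. Hence $g(2t)\le32g(t)$ and $g'/32\le a\le g'$. Condition \eqref{KO} holds because
\[
\int_{T_k}^{T_{k+1}}\frac{dt}{t\sqrt{a(t)}}\le\frac6{T_k}\log\frac{T_{k+1}}{T_k}\le12\Big(\frac{N}{T_k}+2^{-k}\Big).
\]

On $[T_k,2T_k]$ we have $g\ge T_k^3/32$. Since $N\ge3$,
\[
\int_1^\infty g(t)\,t^{-2(N-1)/(N-2)}\,dt\ge c\sum_kT_k^{2-2/(N-2)}=\infty .
\]
Equivalently, $g(\theta|x|^{2-N})$ is not integrable near the origin for any $\theta>0$. Therefore $C_{2,g^*}(\{z\})=0$. If $\theta\delta_z$ were good for some $\theta>0$, the spherical means of the solution about $z$ would be asymptotic to $\theta\Gamma$. By Jensen's inequality, $g(v_{\theta\delta_z})$ would then not be integrable. So $V_{\{z\}}=0$.

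On the other hand, $\delta_z$ is $0$-admissible. We show by induction that $y_k$ is finite and $u_k\le T_k$. For $k=0$ we have $y_0=u_0=1$. Suppose the assertion holds for $k$. Since $a\le T_k^2$ on $[0,S_{k+1}]$ and $T_k\cosh(2^{-k}T_k)<S_{k+1}$, comparison with the linear equation gives
\[
\Lambda_{r_k}(u_k)\le\Lambda_{r_k}(T_k)\le\exp(2^{-k}T_k).
\]
So $y_{k+1}$ is finite. As $y_kr_k^{2-N}\le u_k$,
\[
u_{k+1}\le u_k\big(1+2^{N-2}\Lambda_{r_k}(u_k)\big)\le S_{k+1}\le T_{k+1}.
\]
Thus $\CC_0(\{z\})\ge1$. By Theorem~\ref{T1} the point $z$ is not removable, and $U_{\{z\}}\ne0$. \qed

\medskip
\noindent\emph{Remark.} The function $g(t)+t-\arctan t$ is strictly convex on $[0,\infty)$ and lies between $g$ and $2g$ there. By Corollary~\ref{C1} it too is an example, with a different doubling constant. It satisfies all the conditions defining the class $\mathcal G_2$ of \cite{Ma} except the $\Delta_2$ condition on the conjugate function.

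\end{document}
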